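\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,booktabs,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}

\newcommand{\myparagraph}[1]{\par\smallskip\noindent\textbf{#1.}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\negl}{\mathrm{negl}}

\title{Confidence Sets without the Normalizing Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the normalizing constant of an exponential family is intractable, confidence sets are built from surrogate losses such as score matching and pseudo-likelihood. They can be far larger than those built from the likelihood. We show, under standard complexity assumptions, that no polynomial-time method avoids this loss. Consider the external field of an Ising model on $p$ spins with known interactions of width $\beta$. The likelihood interval can be computed when $\beta<1$. For every $\beta>1$ and every polynomial sample size, if one-way permutations exist, each polynomial-time confidence interval is longer than the likelihood interval by a factor $p^{1/2-\varepsilon}$ on some models. Pseudo-likelihood never loses more than $O(\sqrt p)$, so the exponent is exact. A matching result holds for score matching. When all parameters are unknown and the width is $\omega(\log p)$, we show that it is NP-hard to find any Ising model within total variation distance $0.99$ of the truth. In contrast, $O(p^2)$ observations suffice statistically, and width $O(\log p)$ is tractable.
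\end{abstract}

\section{INTRODUCTION}

Likelihood theory prescribes the size and shape of a confidence set: an ellipsoid around the maximum likelihood estimator (MLE), determined by the Fisher information. This prescription now has finite-sample justifications \cite{bach,spokoiny,ob}. Liu and Harchaoui \cite{lh} gave one for all generalized self-concordant losses. It yields a Wald confidence set once the sample size exceeds a critical value governed by the smallest eigenvalue of the Hessian.

For exponential families, their theory offers two options. The likelihood gives a set of the optimal order, but it involves the normalizing constant. Score matching \cite{hyvarinen} does not involve this constant, and neither does its discrete relative, pseudo-likelihood \cite{besag75}. These losses give sets that are easy to compute but larger. The loss of efficiency has been studied since Besag \cite{besag77}, and Koehler, Heckett and Risteski \cite{khr} showed that it is severe for multimodal distributions. One would like a method that is both computationally and statistically efficient. Shah, Shah and Wornell \cite{ssw} raised this question for a class of truncated exponential families.

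The classical hardness results do not answer it. They concern particular routes to an estimate, such as evaluating the likelihood \cite{sly,pabbaraju} or inverting the map from parameters to moments \cite{bgs,montanari}. An estimator holds samples from the model, and samples reveal quantities that are hard to compute without them.

We answer the question negatively, for all polynomial-time estimators, in the most familiar unnormalized family. We also locate the two thresholds at which inference becomes hard; see Tab.~\ref{tab:summary}.

\begin{table}[h]
\caption{Polynomial-time inference for Ising models of width $\beta$ on $p$ spins. The last column is new.}
\label{tab:summary}
\centering
\begin{tabular}{lll}
\toprule
\textbf{Goal} & \textbf{Tractable} & \textbf{Hard}\\
\midrule
Interval for the field, of likelihood length & $\beta<1$ & every fixed $\beta>1$\\
Interval longer by a factor $\Gamma$, fixed $\beta>1$ & $\Gamma=O(\sqrt p)$ & $\Gamma=p^{1/2-\varepsilon}$\\
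Parameters accurate in total variation & $\beta=O(\log p)$ & $\beta=\omega(\log p)$\\
\bottomrule
\end{tabular}
\end{table}

\myparagraph{Outline}
Sec.~\ref{sec:problem} describes the models and the competing confidence sets. Sec.~\ref{sec:main} states the two lower bounds and sketches their proofs. Sec.~\ref{sec:app} treats score matching and the Cram\'er--Rao bound for the full Ising family. Complete proofs are in the appendix.

\section{PROBLEM FORMULATION}\label{sec:problem}

An \emph{Ising model} is a distribution on $\{\pm1\}^p$ proportional to $\exp(\frac12z^\top Jz+h^\top z)$, where $J$ is symmetric with zero diagonal. Its \emph{width} is $\max_i(|h_i|+\sum_j|J_{ij}|)$. Our first result needs only one unknown parameter. A \emph{field model} is specified by known $J$, $h$ and a nonempty set $U$ of spins:
\[
P_\theta(z)\propto\exp\Big(\tfrac12z^\top Jz+h^\top z+\theta\,t(z)\Big),\qquad t(z):=\sum_{i\in U}z_i,\qquad\theta\in[-1,1].
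\]
Its width is that of $(J,h)$. We observe i.i.d.\ $Z_1,\dots,Z_n$ from $P_{\theta_\star}$. The Fisher information is $H(\theta):=\Var_\theta(t)$, and $H_\star:=H(\theta_\star)$. The Wald interval has length of order $(nH_\star)^{-1/2}$.

\begin{example}[Likelihood]
Let $\bar t$ be the sample mean of $t$. Inverting the likelihood score gives
\[
\mathcal C_{\rm ML}(\delta):=\Big\{\theta:|\bar t-\E_\theta t|\le p\sqrt{2\log(2/\delta)/n}\Big\}.
\]
Computing this interval requires $\E_\theta t$, the derivative of the log-normalizing constant.
\end{example}

\begin{example}[Pseudo-likelihood]
Let $\Psi(\theta;z):=\sum_{i\in U}[z_i-\tanh((Jz)_i+h_i+\theta)]$, and let $\Psi_n(\theta)$ be its sample mean. The interval
\[
\mathcal C_{\rm PL}(\delta):=\Big\{\theta:|\Psi_n(\theta)|\le\sqrt{(1+\beta)|U|/(n\delta)}\Big\},
\]
where $\beta$ bounds the width, can be found by bisection.
\end{example}

\myparagraph{Polynomial-time procedures}
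Throughout, $n=n(p)$ is bounded by an arbitrary polynomial in $p$. Some bound is needed, since for $n\ge2^p$ exhaustive summation takes time polynomial in $n$. A procedure for field models receives $(J,h,U)$ and the whole sample. It may be randomized, and it runs in time polynomial in $p$. Real numbers are represented with polynomially many bits.

\section{MAIN RESULTS}\label{sec:main}

\subsection{Preliminaries}

The following benchmarks come from standard arguments \cite{bach,chatterjee,gt}, which are recalled in Appx.~\ref{app:examples}.

\begin{proposition}\label{prop:upper}
Consider a field model of width at most $\beta$. Both intervals above have coverage at least $1-\delta$ for every $n$.
\begin{enumerate}
\item[(a)] If $H_\star\ge\rho p^2$ and $n\ge C\rho^{-2}\log(2/\delta)$, then $\mathcal C_{\rm ML}(\delta)$ has length at most $C\sqrt{\log(2/\delta)/(\rho nH_\star)}$ whenever it contains $\theta_\star$.
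\item[(b)] The length of $\mathcal C_{\rm PL}(\delta)$ is always at most $C_\beta\sqrt{p/(\delta nH_\star)}$.
\item[(c)] For fixed $\beta<1$, the MLE $\theta_n$ and $H(\theta_n)$ can be computed within $\eta$, with probability $1-\eta$, in time polynomial in $p$, $n$ and $1/\eta$.
\end{enumerate}
\end{proposition}

\subsection{Assumptions}

A sequence indexed by $\kappa$ is \emph{negligible}, written $\negl$, if it is $O(\kappa^{-a})$ for every $a$.

\begin{assumption}[One-way permutations]\label{asmp:owp}
There are permutations $\pi_\kappa$ of $\{0,1\}^\kappa$, computed by circuits of polynomial size, such that every family of polynomial-size circuits recovers a uniform $x$ from $\pi_\kappa(x)$ with negligible probability.
\end{assumption}

This is a basic assumption of cryptography. It follows, for instance, from the hardness of discrete logarithms. Some assumption is unavoidable: if $\mathrm P=\mathrm{NP}$, approximate counting \cite{stockmeyer} computes the MLE in polynomial time.

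\subsection{Main Results}

Our first theorem shows that neither the factor $\sqrt p$ in Prop.~\ref{prop:upper}(b) nor the threshold in Prop.~\ref{prop:upper}(c) can be substantially improved.

\begin{theorem}\label{thm:main}
Suppose that Asm.~\ref{asmp:owp} holds and fix $\beta>1$. There is $\rho=\rho(\beta)>0$ with the following property. For every $\varepsilon\in(0,1/2)$, every polynomially bounded $n(p)\ge1$ and every polynomial-time estimator $\hat\theta$, there are field models and parameters $\theta_\star$, one for each large $p$, such that $H_\star\ge\rho p^2$ and
\[
\Prob_{\theta_\star}\Big(\sqrt{nH_\star}\,|\hat\theta-\theta_\star|\le p^{1/2-\varepsilon}\Big)\longrightarrow0\qquad\text{as }p\to\infty.
\]
Both the field model and the Ising model $P_{\theta_\star}$ have width at most $\beta$.
\end{theorem}

Applying the theorem to the midpoint of an interval gives the following.

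\begin{corollary}\label{cor:interval}
In the setting of Thm.~\ref{thm:main}, let a polynomial-time interval have coverage $1-\delta$ on all field models of width at most $\beta$. Then, on a sequence of models with $H_\star\ge\rho p^2$, its length exceeds $p^{1/2-\varepsilon}(nH_\star)^{-1/2}$ with probability at least $1-\delta-o(1)$.
\end{corollary}

These models are statistically benign. The negative log-likelihood is $(2p,2)$-generalized self-concordant, its Hessian is not random, and its normalized gradient is bounded by $2/\sqrt\rho$. The critical sample size of \cite{lh} is therefore $O(\log(e/\delta))$, in agreement with Prop.~\ref{prop:upper}(a). The gap persists for $n=p^{100}$.

At bounded width a polynomial-time method still converges, only more slowly. Our second theorem shows that even this fails at larger width. Here $J$ and $h$ are unknown, and no cryptographic assumption is used.

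\begin{theorem}\label{thm:np}
Let $\beta_p/\log p\to\infty$. Suppose that a randomized polynomial-time algorithm, given polynomially many samples from any Ising model $P$ of width at most $\beta_p$, returns with probability at least $1/2$ the parameters of an Ising model $\hat P$ on the same spins with $\TV(\hat P,P)\le0.99$. Then $\mathrm{NP}=\mathrm{RP}$. No restriction is placed on the graph or the width of $\hat P$.
\end{theorem}

In particular, one cannot compute even one point of a valid confidence set of total variation diameter $0.99$. Without a time constraint, $O(p^2/\eta^2)$ samples give accuracy $\eta$ at any width \cite{dmr}. For $\beta_p=O(\log p)$, polynomial time suffices \cite{km}.

We now sketch the proofs. For Thm.~\ref{thm:main}, we build a model with two phases whose log-odds, after rescaling the parameter, are about $2(\theta-\theta_\star)$. The balance point $\theta_\star$ is determined by $(J,h)$. The MLE computes this point and compares it with the observed phase frequencies, which gives error $n^{-1/2}$.

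The balance point is essentially a sum of $K\approx p$ averages, each over $N$ hard-core bits of the one-way permutation, where $N$ is slightly larger than $n$. Each observation reveals one bit of each average. If the unrevealed bits were truly random, they would leave an uncertainty of $\sqrt{K/N}\approx\sqrt{p/n}$.

The bits are not random, since the description of the model may be much shorter than $n$. We therefore generate them by a Nisan--Wigderson design \cite{nw}, so that each is unpredictable given the model and the certificates of all the others. Their sum then plays the role of the score in a van Trees argument \cite{gl95} that is valid for polynomial-time estimators.

For Thm.~\ref{thm:np}, the samples come from an explicit set of configurations. A satisfying assignment of a given formula creates many further configurations that are never observed. An accurate $\hat P$ has to suppress them. We mask the variables so that a pairwise energy can do this only if certain signs, read from its coefficients, spell out the assignment.

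\subsection{Discussion}

\myparagraph{Comparison to earlier hardness results}
The lower bounds of \cite{bgs,montanari} apply to algorithms that see only the sufficient statistics, and those of \cite{pabbaraju} to evaluating the likelihood or its gradient. Bogdanov, Mossel and Vadhan \cite{bmv} need unobserved spins. Cryptographic lower bounds are known for generating new samples from given ones \cite{dds}, including for Ising models of bounded width \cite{rv}. They do not limit the accuracy of parameter estimates.

The closest predecessor of Thm.~\ref{thm:np} is due to Bez\'akov\'a et al.\ \cite{bbcsv}. They used unobserved configurations of large weight to show that \emph{testing} a given Ising model is hard at width $\omega(\log p)$. An estimator is free to choose its own model and to penalize whatever it has not seen. The masking step removes this freedom.

\myparagraph{Borrowed tools}
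Encoding a spin by the phase of a gadget goes back to work on the hardness of sampling \cite{sly}. Curie--Weiss blocks are used for this purpose in \cite{gkk}. Our masking combines secret sharing, as in private circuits \cite{isw}, with Chaum's parity protocol \cite{chaum}.

\myparagraph{Scope}
Both theorems are worst-case statements. The models in Thm.~\ref{thm:main} sit at a point of phase coexistence, and special classes such as ferromagnets may be easier. The case $\beta=1$ is not covered. Thm.~\ref{thm:np} concerns estimators that return Ising parameters, not arbitrary descriptions of a distribution.

\section{EXAMPLES AND APPLICATIONS}\label{sec:app}

\subsection{Score Matching}

Consider densities proportional to $\exp(h(z)+\theta z_1)$ on $\mathbb R^p$, where $h$ is a known polynomial of degree four and $\theta\in\mathbb R$. These are submodels of the polynomial families studied in \cite{pabbaraju}. The score matching estimator is $\hat\theta_{\rm SM}=-n^{-1}\sum_i\partial_1h(Z_i)$.

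\begin{proposition}\label{prop:sm}
Suppose that Asm.~\ref{asmp:owp} holds. For every $\varepsilon\in(0,1/2)$, every polynomially bounded $n(p)\to\infty$ and every polynomial-time estimator $\hat\theta$, there is a sequence of such models, with the coefficients of $h$ of size $O(p)$, along which
\[
|\theta_n-\theta_\star|=O_{\Prob}\big(n^{-1/2}\big),\qquad
\E(\hat\theta_{\rm SM}-\theta_\star)^2\le\frac{9p}n,\qquad
\Prob\Big(|\hat\theta-\theta_\star|\le\frac{p^{1/2-\varepsilon}}{\sqrt n}\Big)\to0 .
\]
\end{proposition}

On these models, the inefficiency of score matching is shared by every polynomial-time method, up to the factor $p^\varepsilon$.

\subsection{The Cram\'er--Rao Bound for the Full Family}

Let $\zeta=(J,h)$ be the full parameter, of dimension $d=p(p+1)/2$, and let $\mathcal I(\zeta)$ be its Fisher information matrix.

\begin{corollary}\label{cor:full}
Suppose that Asm.~\ref{asmp:owp} holds. Fix $\beta>1$ and $\varepsilon\in(0,1)$, and let $n\ge p^4$ be polynomially bounded. No polynomial-time estimator satisfies
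\[
\E_\zeta\big[(\hat\zeta-\zeta)(\hat\zeta-\zeta)^\top\big]\preceq p^{1-\varepsilon}\,\mathcal I(\zeta)^{-1}/n
\]
for all large $p$ and all Ising models of width at most $\beta$.
\end{corollary}

\begin{thebibliography}{99}\small
\bibitem{bach} F.~Bach. Self-concordant analysis for logistic regression. \emph{Electron. J. Stat.}, 2010.
\bibitem{besag75} J.~Besag. Statistical analysis of non-lattice data. \emph{The Statistician}, 1975.
\bibitem{besag77} J.~Besag. Efficiency of pseudolikelihood estimation for simple Gaussian fields. \emph{Biometrika}, 1977.
\bibitem{bbcsv} I.~Bez\'akov\'a, A.~Blanca, Z.~Chen, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Lower bounds for testing graphical models: colorings and antiferromagnetic Ising models. \emph{JMLR}, 2020.
\bibitem{bmv} A.~Bogdanov, E.~Mossel, and S.~Vadhan. The complexity of distinguishing Markov random fields. In \emph{RANDOM}, 2008.
\bibitem{bgs} G.~Bresler, D.~Gamarnik, and D.~Shah. Hardness of parameter estimation in graphical models. In \emph{NeurIPS}, 2014.
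\bibitem{bd} R.~Bubley and M.~Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. In \emph{FOCS}, 1997.
\bibitem{chatterjee} S.~Chatterjee. Estimation in spin glasses: a first step. \emph{Ann. Statist.}, 2007.
\bibitem{chaum} D.~Chaum. The dining cryptographers problem. \emph{J. Cryptology}, 1988.
\bibitem{dds} A.~De, I.~Diakonikolas, and R.~Servedio. Learning from satisfying assignments. In \emph{SODA}, 2015.
\bibitem{dmr} L.~Devroye, A.~Mehrabian, and T.~Reddad. The minimax learning rates of normal and Ising undirected graphical models. \emph{Electron. J. Stat.}, 2020.
\bibitem{drst} I.~Diakonikolas, P.~Raghavendra, R.~Servedio, and L.-Y.~Tan. Average sensitivity and noise sensitivity of polynomial threshold functions. \emph{SIAM J. Comput.}, 2014.
\bibitem{gkk} A.~Galanis, A.~Kalavasis, and A.~V.~Kandiros. On sampling from Ising models with spectral constraints. In \emph{RANDOM}, 2024.
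\bibitem{gt} C.~Geyer and E.~Thompson. Constrained Monte Carlo maximum likelihood for dependent data. \emph{JRSS B}, 1992.
\bibitem{gl95} R.~Gill and B.~Levit. Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli}, 1995.
\bibitem{gl89} O.~Goldreich and L.~Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.
\bibitem{hyvarinen} A.~Hyv\"arinen. Estimation of non-normalized statistical models by score matching. \emph{JMLR}, 2005.
\bibitem{isw} Y.~Ishai, A.~Sahai, and D.~Wagner. Private circuits: securing hardware against probing attacks. In \emph{CRYPTO}, 2003.
\bibitem{km} A.~Klivans and R.~Meka. Learning graphical models using multiplicative weights. In \emph{FOCS}, 2017.
\bibitem{khr} F.~Koehler, A.~Heckett, and A.~Risteski. Statistical efficiency of score matching: the view from isoperimetry. In \emph{ICLR}, 2023.
\bibitem{lh} L.~Liu and Z.~Harchaoui. Confidence sets under generalized self-concordance. arXiv:2301.00260.
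\bibitem{montanari} A.~Montanari. Computational implications of reducing data to sufficient statistics. \emph{Electron. J. Stat.}, 2015.
\bibitem{nw} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 1994.
\bibitem{odonnell} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{ob} D.~Ostrovskii and F.~Bach. Finite-sample analysis of M-estimators using self-concordance. \emph{Electron. J. Stat.}, 2021.
\bibitem{pabbaraju} C.~Pabbaraju, D.~Rohatgi, A.~Sevekari, H.~Lee, A.~Moitra, and A.~Risteski. Provable benefits of score matching. In \emph{NeurIPS}, 2023.
\bibitem{rv} A.~Risteski and T.-D.~Vuong. A computational phase transition for learning-to-sample from Ising models. Preprint, 2026.
\bibitem{ssw} A.~Shah, D.~Shah, and G.~Wornell. A computationally efficient method for learning exponential family distributions. In \emph{NeurIPS}, 2021.
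\bibitem{sly} A.~Sly. Computational transition at the uniqueness threshold. In \emph{FOCS}, 2010.
\bibitem{spokoiny} V.~Spokoiny. Parametric estimation. Finite sample theory. \emph{Ann. Statist.}, 2012.
\bibitem{stockmeyer} L.~Stockmeyer. The complexity of approximate counting. In \emph{STOC}, 1983.
\bibitem{vv} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 1986.
\end{thebibliography}

\appendix

\section{Proof of main results}

Secs.~\ref{app:model}--\ref{app:vantrees} prove Thm.~\ref{thm:main}, and Sec.~\ref{app:np} proves Thm.~\ref{thm:np}. We use two notions from Appx.~\ref{app:tools}. A \emph{soft spin} of stiffness $m$ is a block of $m$ spins with law $\nu_m$, a sign $\sigma$ and a value $M=\sigma+O_{\Prob}(m^{-1/2})$. A random variable $R$ is \emph{small} under $Q$ if $\E_Qe^{\sqrt\kappa|R|}\le2$. The constants $c,C>0$ do not depend on $p$, which is always large.

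\subsection{The hard models}\label{app:model}

\myparagraph{Hidden bits}
By the Goldreich--Levin theorem (Appx.~\ref{app:cited}), we may assume that $\pi=\pi_\kappa$ has a hard-core predicate $b:\{0,1\}^\kappa\to\{\pm1\}$. Let $C_0\ge1$ be the integer fixed below, and let $\kappa$ be the power of two in $[p^a,2p^a)$, where $a:=\varepsilon/(8C_0)$. Choose $N=\kappa^A$, with $A$ an integer, so that
\begin{equation}\label{eq:N}
2\kappa^2n\le N\le2\kappa^3n .
\end{equation}
Then $A$ is bounded, and $p$, $n$ and $N$ are polynomial in $\kappa$.

Identify $i\in[N]$ with a polynomial of degree less than $A$ over the field $\mathbb F_\kappa$. For a seed $s\in\{0,1\}^{\mathbb F_\kappa\times\mathbb F_\kappa}$, put
\[
y_i(s):=(s_{u,i(u)})_{u\in\mathbb F_\kappa}\in\{0,1\}^\kappa .
\]
Two distinct indices read fewer than $A$ common positions of $s$.

Given $s$, we can construct in polynomial time a NAND circuit with input $(i,x)$ that tests whether $\pi(x)=y_i(s)$ and computes $b(x)$. As $A\le\kappa$, we can pad it to exactly $L:=\kappa^{C_0}$ wires, where $C_0$ depends only on $\pi$ and $b$. Set
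\[
m:=L^6,\qquad K:=\lfloor p/(2L^7)\rfloor,\qquad m_0:=p-KL^7 .
\]
These choices give
\begin{equation}\label{eq:sizes}
m_0\ge p/2,\qquad m_0\ge\kappa^4K,\qquad\sqrt K/\kappa^2\ge2p^{1/2-\varepsilon}.
\end{equation}

Draw independent uniform seeds $s_1,\dots,s_K$ and signs $\xi_1,\dots,\xi_K$. We call this collection the \emph{key}. For $j=(k,i)\in[K]\times[N]$, define the \emph{witness} $x_j:=\pi^{-1}(y_i(s_k))$ and the bit $b_j:=\xi_kb(x_j)$.

\begin{lemma}\label{lem:nw}
Let $F\in[-1,1]$ be computed by a randomized circuit of polynomial size from the key and the witnesses $(x_{j'})_{j'\ne j}$. Then $|\E[b_jF]|$ is negligible, uniformly over $j$ and over circuits of a given polynomial size.
\end{lemma}
\begin{proof}
Let $j=(k,i)$. Condition on the whole key except the $\kappa$ positions of $s_k$ that form $y:=y_i(s_k)$. Every other witness is now a function of fewer than $A$ bits of $y$, so it can be read from a table with at most $2^A$ entries. Thus $F$ is computed from the uniform string $y$ by a circuit of polynomial size. The claim follows from the hard-core property.
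\end{proof}

\myparagraph{Cells}
For bits $u,v,w$, the polynomial
\begin{equation}\label{eq:and}
uv-2uw-2vw+3w
\end{equation}
is zero if $w=uv$ and at least one otherwise. Add the corresponding penalties over the gates of the $k$th circuit, together with a unit penalty for failing the test. In $\pm1$ variables this gives a multilinear quadratic polynomial $E_k$ whose coefficients have absolute sum at most $CL$. On $\{\pm1\}^L$ it has exactly $N$ zeros, one for each index $i$, and it is at least one elsewhere. The $i$th zero can be computed from the key and $x_{(k,i)}$. We order the wires so that its first coordinate is $b(x_{(k,i)})$.

Cell $k$ consists of $L$ soft spins of stiffness $m$, with values $M_k\in\mathbb R^L$. Its output is $X_k:=\xi_kM_{k,1}$. For $\sigma=\pm1$, define a probability measure $\mu_k^\sigma$ and a constant $Z_k^\sigma$ by
\[
Z_k^\sigma\,\mu_k^\sigma:=2^L\exp\{-LE_k(M_k)+\sigma X_k\}\,\nu_m^{\otimes L}.
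\]

\begin{lemma}\label{lem:cell}
The following hold uniformly over keys.
\begin{enumerate}
\item[(a)] $Z_k^\sigma=\sum_iw^\sigma_{(k,i)}+\negl$, where $w_j^\sigma=(1+o(1))e^{\sigma b_j}$. Given the key and $x_j$, one can compute $w_j^\sigma$ to any inverse polynomial accuracy in polynomial time, with negligible failure probability.
\item[(b)] Given the key and the witnesses of $\kappa$ independent uniform indices of cell $k$, one can sample $\mu_k^\sigma$ in polynomial time with negligible error in total variation.
\item[(c)] Under $\mu_k^\sigma$, the sub-Gaussian norm of $X_k$ is at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q_\tau$ be $\nu_m^{\otimes L}$ conditioned on the signs $\tau\in\{\pm1\}^L$. Then
\[
Z_k^\sigma\mu_k^\sigma=\sum_\tau e^{-LE_k(\tau)+\sigma\xi_k\tau_1}\,e^{R_\tau}Q_\tau,\qquad
R_\tau:=-L[E_k(M_k)-E_k(\tau)]+\sigma\xi_k(M_{k,1}-\tau_1).
\]
With $\Delta:=\|M_k-\tau\|_\infty$, we have
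\[
|R_\tau|\le CL^2(\Delta+\Delta^2)\le C(1+m\Delta^2)/L,\qquad\E_{Q_\tau}e^{cm\Delta^2}\le2L .
\]
Since $L\ge\kappa$, Jensen's inequality shows that $R_\tau$ is small. Lem.~\ref{lem:tilt} gives $\E_{Q_\tau}e^{R_\tau}=1+o(1)$. The terms with $E_k(\tau)\ge1$ therefore have total mass at most $C2^Le^{-L}$.

For the zero $\tau$ associated with $j$, put $w_j^\sigma:=e^{\sigma b_j}\E_{Q_\tau}e^{R_\tau}$. Replacing $e^{R_\tau}$ by $\min(e^{R_\tau},e)$ changes this negligibly, by Lem.~\ref{lem:tilt}. A Monte Carlo average then proves (a).

For (b), take a uniform index, form its $\tau$ and draw from $Q_\tau$. Accept with probability $e^{\sigma b_j-1}\min(e^{R_\tau-1},1)$. An accepted draw has the required law up to a negligible error. Each round succeeds with probability at least $c$, so $\kappa$ rounds suffice.

For (c), apply Lem.~\ref{lem:tilt} with $F=\exp\{(M_{k,1}-\tau_1)^2\}$ to each term of the mixture.
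\end{proof}

\myparagraph{The full model}
Let $B:=\sum_kX_k$. Let $\bar B$ be the integer nearest to $K\,\E\int X_1\,d\mu_1^+$, where the expectation is over the key. Then $|\bar B|\le CK$. This number does not depend on the key, so it can be built into our circuits.

Add one soft spin of stiffness $m_0$, the \emph{hub}, with sign $\sigma$ and value $M_0=\sigma+D$. Define
\begin{equation}\label{eq:model}
P^\vartheta\propto\exp\Big\{\vartheta M_0+M_0B-\tfrac12\bar BM_0^2-L\sum_kE_k(M_k)\Big\}\;\nu_{m_0}\otimes\nu_m^{\otimes KL}.
\end{equation}
This is a field model on $m_0+KLm=p$ spins, and it can be written down from the key in polynomial time. The set $U$ is the hub, and $\vartheta=\alpha m_0\theta$ with $\alpha$ as in Appx.~\ref{app:soft}. We take the true parameter to be
\begin{equation}\label{eq:star}
\vartheta_\star:=\frac12\sum_{k=1}^K\log\frac{Z_k^-}{Z_k^+}.
\end{equation}

Flipping $\xi_k$ exchanges $(Z_k^+,\mu_k^+)$ with $(Z_k^-,\mu_k^-)$ and changes the sign of $X_k$. Hence the terms in \eqref{eq:star} are independent and symmetric, and $\int X_k\,d\mu_k^-$ has the law of $-\int X_k\,d\mu_k^+$. All these variables are bounded, by Lem.~\ref{lem:cell}. By Hoeffding's inequality, all but a negligible fraction of keys satisfy
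\begin{equation}\label{eq:typical}
|\vartheta_\star|\le\kappa\sqrt K,\qquad\Big|\sum_k\int X_k\,d\mu_k^\sigma-\sigma\bar B\Big|\le\kappa\sqrt K\quad(\sigma=\pm1).
\end{equation}
We call such keys \emph{typical}.

The blocks themselves contribute at most $\beta_0<\beta$ to the width. The exponent in \eqref{eq:model} adds at most $CL^2/m$ for a spin in a cell, and at most $C(K+|\vartheta|)/m_0$ for a spin in the hub. For a typical key, both $P^0$ and $P^{\vartheta_\star}$ therefore have width at most $\beta$, and $|\theta_\star|\le1$.

\subsection{Simulating the sample}\label{app:sim}

Let $Q$ be the following law: draw the hub from $\nu_{m_0}$, and then draw the cells independently from $\mu_k^\sigma$. Substituting $M_0=\sigma+D$ in \eqref{eq:model} and using \eqref{eq:star} gives the exact identity
\begin{equation}\label{eq:factor}
P^\vartheta\propto e^{\sigma(\vartheta-\vartheta_\star)}\,e^{R_\vartheta}Q,\qquad
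R_\vartheta:=D(B-\sigma\bar B+\vartheta)-\tfrac12\bar BD^2 .
\end{equation}
Let $\tilde P^\vartheta\propto e^{R_\vartheta}Q$, so that $\tilde P^{\vartheta_\star}=P^{\vartheta_\star}$. Put $\omega:=\sqrt{K/n}$.

\begin{lemma}\label{lem:hub}
For a typical key and $|\vartheta-\vartheta_\star|\le\sqrt K$, the variable $R_\vartheta$ is small under $Q$. Moreover:
\begin{enumerate}
\item[(a)] Under $P^{\vartheta_\star}$, $\E M_0=o(1)$ and $\E M_0^2=1+o(1)$. If $|\vartheta-\vartheta_\star|\le1$, then $c\le\Var_{P^\vartheta}(M_0)\le C$.
\item[(b)] If $|\vartheta-\vartheta_\star|\le\omega$, then $\TV\big((\tilde P^\vartheta)^{\otimes n},(P^{\vartheta_\star})^{\otimes n}\big)\le C\kappa^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_1:=\sqrt{m_0}\,D$ and $Y_2:=(B-\sigma\bar B+\vartheta)/(\kappa\sqrt K)$. Under $Q$, both have sub-Gaussian norm at most $C$. For $Y_2$ this follows from \eqref{eq:typical}, Lem.~\ref{lem:cell}(c) and the independence of the cells given $\sigma$. By \eqref{eq:sizes},
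\[
|R_\vartheta|\le\kappa\sqrt{K/m_0}\,|Y_1Y_2|+CKY_1^2/m_0\le C(Y_1^2+Y_2^2)/\kappa .
\]
So $R_\vartheta$ is small. By Lem.~\ref{lem:tilt}, under $\tilde P^\vartheta$ we have $\Prob(\sigma=1)=1/2+o(1)$ and $\E D^2\le C/m_0$. Together with \eqref{eq:factor}, this proves (a).

The laws $\tilde P^\vartheta$ form an exponential family with sufficient statistic $D$. The Kullback--Leibler divergence between the products in (b) is thus at most $Cn\omega^2/m_0\le C\kappa^{-4}$. Pinsker's inequality proves (b).
\end{proof}

In particular, $H_\star=(1+o(1))(\alpha m_0)^2\ge\rho p^2$ for some $\rho=\rho(\beta)>0$.

We now describe a polynomial-size \emph{simulator}. In each cell, list $\kappa^2n$ independent uniform indices. The simulator receives the key, the lists, the witnesses of the listed indices, and a hint
\[
\tilde\vartheta:=\vartheta_\star+V,\qquad V\text{ uniform on }[-\omega,\omega]\text{ and independent of everything else}.
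\]
It draws from $Q$ by Lem.~\ref{lem:cell}(b) and accepts with probability $\min(e^{R_{\tilde\vartheta}-1},1)$. It uses at most $\kappa$ such rounds per observation, and returns a default value if it fails. For a typical key, Lems.~\ref{lem:hub} and \ref{lem:tilt} show that this produces $n$ independent draws from $\tilde P^{\tilde\vartheta}$, up to a negligible error. The simulator then runs the estimator and returns $\hat\vartheta:=\alpha m_0\hat\theta$.

By Lem.~\ref{lem:hub}(b), for each typical key, the law of $\hat\vartheta$ is within $C\kappa^{-2}$ in total variation of its law on a true sample.

\subsection{A van Trees inequality for polynomial-time estimators}\label{app:vantrees}

\begin{proposition}\label{prop:vt}
Let $r:=\omega/\kappa^2$. For a random key, the output of the simulator satisfies $\Prob(|\hat\vartheta-\vartheta_\star|\le r)\le C\kappa^{-1/2}$.
\end{proposition}
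\begin{proof}
Condition on the lists, which are independent of the key. Let $\mathcal J$ be the set of unlisted pairs $(k,i)$. By \eqref{eq:N}, $|\mathcal J|\ge KN/2$. Let $\psi$ be the projection of $\mathbb R$ onto $[-2r,2r]$, and let $q:=\Prob(|\hat\vartheta-\vartheta_\star|\le r)$.

\emph{Step 1. Bound the score.} For $j'\ne j$, Lem.~\ref{lem:nw} with $F=b_{j'}$ gives $\E[b_jb_{j'}]=\negl$. Hence $\E(\sum_{j\in\mathcal J}b_j)^2\le2|\mathcal J|$, and
\begin{equation}\label{eq:cs}
\sum_{j\in\mathcal J}\E\big[b_j\psi(\hat\vartheta-\vartheta_\star)\big]\le2r\sqrt{2|\mathcal J|}.
\end{equation}

\emph{Step 2. Remove one bit from the target.} Fix $j\in\mathcal J$. Evaluate \eqref{eq:star} with the sums of Lem.~\ref{lem:cell}(a), but replace both $w_j^+$ and $w_j^-$ by $1$. Let $\vartheta_j$ be a Monte Carlo approximation of the result to accuracy $N^{-2}$, using fresh randomness. It is computed in polynomial time from the key and the witnesses other than $x_j$.

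Recall that $Z_k^\pm\asymp N$ and $w_j^\pm=(1+o(1))e^{\pm b_j}$. If $b_j=1$, the replacement lowers $Z_k^+$ and raises $Z_k^-$, each by an amount of order one. If $b_j=-1$, it does the opposite. So, except with negligible probability,
\begin{equation}\label{eq:shift}
c/N\le b_j(\vartheta_j-\vartheta_\star)\le C/N .
\end{equation}
We have $C/N\le r$, because $rN\ge2\sqrt{Kn}$. The function $\psi$ is nondecreasing and has slope one on $[-2r,2r]$. Therefore
\begin{equation}\label{eq:gain}
\E\big[b_j\{\psi(\hat\vartheta-\vartheta_\star)-\psi(\hat\vartheta-\vartheta_j)\}\big]\ge cq/N-\negl .
\end{equation}

\emph{Step 3. Remove it from the estimate.} Let $\hat\vartheta_j$ be the output of the simulator when the hint is $\vartheta_j+V$. Given the key and $\vartheta_j$, on the event \eqref{eq:shift}, the laws of the two hints are within $C/(N\omega)$ in total variation. Replacing $\hat\vartheta$ by $\hat\vartheta_j$ thus changes $\E[b_j\psi(\hat\vartheta-\vartheta_j)]$ by at most $Cr/(N\omega)+\negl$.

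Since $j$ is unlisted, $\psi(\hat\vartheta_j-\vartheta_j)/(2r)$ is computed without $x_j$. Lem.~\ref{lem:nw} applies to it, and we get
\begin{equation}\label{eq:orth}
\big|\E[b_j\psi(\hat\vartheta-\vartheta_j)]\big|\le Cr/(N\omega)+\negl .
\end{equation}

\emph{Step 4. Combine.} Sum \eqref{eq:gain} and \eqref{eq:orth} over $j\in\mathcal J$ and compare with \eqref{eq:cs}. This gives
\[
q\le\frac{CrN}{\sqrt{|\mathcal J|}}+\frac{Cr}\omega+\negl\le\frac C{\kappa^2}\sqrt{\frac Nn}+\frac C{\kappa^2}\le C\kappa^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
By Prop.~\ref{prop:vt} and averaging, there is a typical key for which the simulator is within $r$ of $\vartheta_\star$ with probability at most $C\kappa^{-1/2}$. The same then holds for the estimator on a true sample. For this key,
\[
\sqrt{nH_\star}\,|\hat\theta-\theta_\star|=(1+o(1))\sqrt n\,|\hat\vartheta-\vartheta_\star|,
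\]
and $\sqrt n\,r=\sqrt K/\kappa^2\ge2p^{1/2-\varepsilon}$ by \eqref{eq:sizes}. The bounds on the width and on $H_\star$ were checked above.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:np}}\label{app:np}

The notation of this subsection is independent of the preceding ones. Let $\varphi$ be a formula on $m$ variables with exactly one satisfying assignment $a\in\{0,1\}^m$. By the Valiant--Vazirani theorem, it is enough to find $a$ with probability $1/3$ in polynomial time. We may assume that $m$ is large.

\emph{Step 1. Create visible and hidden solutions.} Take vectors $e,x,v,s,s'\in\{0,1\}^m$. For each $j$, impose the local condition
\[
s_j+s_j'=1\ \text{ if }e_j=0,\qquad s_j=s_j'=x_j\ \text{ if }e_j=1 .
\]
Also require that either $e=x=v=0$, or that $e$ has exactly one nonzero entry and $\varphi(x)=1$. There are $2^m$ \emph{visible} solutions, with $e=0$. For each $j$ there are $2^{2m-1}$ \emph{hidden} solutions of type $j$, with $e_j=1$. In these, $s_j=s_j'=a_j$.

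Call $s_j$ and $s_j'$ the \emph{exposed} variables. Copy each of them into a new variable. Check each local condition on the copies by a NAND circuit of constant size. The rest of the checking circuit reads only the results of these checks and $(e,x,v)$. We obtain a system of equations over $\mathbb F_2$ of the forms
\[
y=1,\qquad y=y',\qquad y=1+y'y'',
\]
with distinct variables in each equation. The auxiliary variables are determined by $(e,x,v,s,s')$, and each exposed variable occurs only in its copy equation. On visible solutions, every variable is a function of at most one $s_j$.

\emph{Step 2. Mask the variables.} Write each exposed variable as the sum modulo two of two new bits, and every other variable as the sum of three. These bits are its \emph{shares}. After padding with zeros, each equation reads $q_1+\dots+q_{13}=0$ modulo two. Here $q_l$ is a constant, a share, or a product of shares of two different unexposed variables.

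For each equation, introduce a bit for each $q_l$ and a bit $g_{ll'}$ for each edge of the complete graph on $13$ vertices. For each vertex, add three bits encoding an integer $w_l$. Impose the definition of $q_l$ and the integer equation
\[
q_l+\sum_{l'\ne l}g_{ll'}=2w_l .
\]
Given the shares, these constraints have $2^{66}$ solutions if the original equation holds, and none otherwise. By \eqref{eq:and} and by squaring the linear equations, we get a quadratic polynomial $E$ that is zero when all constraints hold and at least one otherwise.

Each solution from Step 1 corresponds to a \emph{fiber} of zeros of $E$, and all fibers have the same size. Let $\mathcal V$ be the union of the visible fibers, and $\mathcal H_j$ the union of the hidden fibers of type $j$. Then $|\mathcal H_j|=2^{m-1}|\mathcal V|$. We need two properties.
\begin{enumerate}
\item[(P1)] A uniform point of $\mathcal V$ can be generated in polynomial time from fair coins, without knowing $a$. Each of its bits depends on a bounded number of the coins.
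\item[(P2)] The average of a multilinear quadratic polynomial $f$ over a fiber is $c_0+\sum_j(c_js_j+c_j's_j')$, with the same coefficients for all fibers. The numbers $c_j,c_j'$ depend only on the degree-two coefficients of $f$ and can be computed in polynomial time.
\end{enumerate}
For (P1), draw $s$, then the shares of each variable, and then the edge bits of each equation.

For (P2), assign every bit that is not a share to a vertex at which it occurs. Fix the shares, and take one or two vertices of an equation. The remaining vertices form a connected graph. So every assignment of the edges at the chosen vertices that has the right parities there extends in the same number of ways. The law of the bits at these vertices therefore depends only on their own values $q_l$. Different equations are independent given the shares.

It follows that the conditional law of any two bits involves at most two shares of each variable, and at most two exposed shares in total. A proper subset of the shares of a variable is uniform. Hence, on a fiber, the law of two bits depends on the solution through at most one exposed variable, and the law of one bit does not depend on it at all. These laws can be found by enumerating a bounded number of coins. This proves (P2).

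\emph{Step 3. Realize the visible set as an Ising model.} Take $m$ disjoint copies of the construction, with $L$ bits in total. Let $P_0$ be uniform on $\mathcal V^m$. An exposed variable is a quadratic function of its two shares, so
\[
f_\star:=-2L\sum_{\text{copies}}\Big[(m+1)E+\sum_j(2a_j-1)(s_j+s_j'-1)\Big]
\]
is quadratic. The bracket is zero on $\mathcal V$ and at least one elsewhere. Thus the law proportional to $e^{f_\star}$ is within $2^Le^{-2L}$ of $P_0$.

We next reduce the width. Write $f_\star$ as a multilinear polynomial in $\pm1$ variables. Let $k$ be a polynomial bound, not depending on $a$, on the absolute sum of its coefficients. Replace each variable by a block of $k$ spins with pairwise couplings $\beta_p/(2k)$, where $p:=kL$, and evaluate $f_\star$ at the block averages. The resulting Ising model $P$ has width at most $\beta_p/2+1\le\beta_p$.

Identify the configurations that are constant on blocks with those of the original $L$ bits. Every other configuration arises from its blockwise majority by flipping $r\ge1$ spins. This costs at least $\beta_pr/2$ in the block couplings and gains at most $2r$ in $f_\star$. Such configurations have total probability at most $(1+e^{2-\beta_p/2})^p-1$. Hence $\TV(P,P_0)=p^{-\omega(1)}$.

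Run the algorithm on samples from $P_0$. With probability at least $1/3$, it returns $\hat P$ with $\TV(\hat P,P_0)\le0.995$. We show that any such $\hat P$ reveals $a$.

\emph{Step 4. Find a copy on which $\hat P$ is nearly flat.} On block-constant configurations, $f:=\log(|\mathcal V|^m\hat P)$ is a quadratic polynomial, known up to its constant term. We have $\E_{P_0}\min(1,e^f)\ge0.005$ and $\E_{P_0}e^f\le1$. So the event $G:=\{|f|\le7\}$ has $P_0(G)\ge0.005-2e^{-7}\ge0.003$.

Draw two independent points from $P_0$, and use $m$ fair bits to choose between them copy by copy. The result has law $P_0$. The value of $f$ at it is a polynomial of degree two in the $m$ bits, and $G$ is the intersection of two of its threshold sets. Let $\gamma_i$ be the conditional $P_0$-probability of $G$ given all copies except the $i$th. The sensitivity bound of Appx.~\ref{app:cited} gives $\sum_i\E[\gamma_i(1-\gamma_i)]\le Cm^{3/4}$. Fix $i$ with $\E[\gamma_i(1-\gamma_i)]\le Cm^{-1/4}$. For any fixed $\eta>0$ and large $m$,
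\[
P_0(\gamma_i\ge1-\eta)\ge\E\gamma_i-Cm^{-1/4}/\eta\ge0.002 .
\]

Fix values of the other copies for which $\gamma_i\ge1-\eta$, and let copy $i$ be uniform on $\mathcal V$. By (P1), $f$ is a polynomial in fair coins whose degree is at most an absolute constant $d_0$. If $f$ is not identically zero, the inequalities of Bonami and Paley--Zygmund give
\[
\Prob\big(f^2>\tfrac14\E f^2\big)\ge\tfrac9{16}\,9^{-d_0}.
\]
With $\eta:=9^{-d_0}/2$, this event meets $G$. Hence $\E f^2\le196$, and the average of $f$ over $\mathcal V$ is at least $-14$.

\emph{Step 5. Read off the assignment.} Apply (P2) to $f$ as a function of copy $i$, and put $c_{ij}:=c_j+c_j'$. The other copies affect only the constant and linear terms, so $c_{ij}$ does not depend on their values. Every exposed variable has mean $1/2$ on $\mathcal V$. The same holds on $\mathcal H_j$, except that $s_j=s_j'=a_j$. So the average of $f$ over $\mathcal H_j$ is at least $-14+(a_j-\frac12)c_{ij}$.

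Sum $\hat P$ over copy $i$ in $\mathcal H_j$ and over the values of the other copies with $\gamma_i\ge1-\eta$. Jensen's inequality yields
\[
1\ge0.002\cdot2^{m-1}\exp\{-14+(a_j-\tfrac12)c_{ij}\}.
\]
For large $m$ this forces $(a_j-\frac12)c_{ij}<0$ for every $j$. Thus $a_j=1$ exactly when $c_{ij}<0$. We compute this candidate for each of the $m$ copies and test it against $\varphi$. \qed

\section{Examples and applications}\label{app:examples}

\begin{proof}[Proof of Prop.~\ref{prop:upper}]
(a) Coverage follows from Hoeffding's inequality. The derivative $H'$ is the third central moment of $t$, so $|H'|\le2pH$. Hence $\theta\mapsto\E_\theta t$ is increasing, with slope at least $H_\star/e$ within distance $1/(2p)$ of $\theta_\star$. If both $\theta$ and $\theta_\star$ lie in the interval, then
\[
|\theta-\theta_\star|\le\frac{2ep}{H_\star}\sqrt{\frac{2\log(2/\delta)}n},
\]
provided the right side is less than $1/(2p)$. The condition on $n$ ensures this. Finally, $p\le\sqrt{H_\star/\rho}$.

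(b) Let $\epsilon_i$ be the $i$th summand of $\Psi(\theta_\star;Z)$. It has mean zero given the other spins, and $\E\epsilon_i^2\le1$. For $j\ne i$, deleting $J_{ij}Z_i$ from $\epsilon_j$ changes it by at most $|J_{ij}|$ and removes its dependence on $Z_i$. So $|\E\epsilon_i\epsilon_j|\le|J_{ij}|$ and $\E\Psi(\theta_\star;Z)^2\le(1+\beta)|U|$. Chebyshev's inequality gives the coverage. The length bound follows from $-\Psi_n'\ge|U|/\cosh^2(\beta+1)$ and $H_\star\le p|U|$.

(c) Flipping spin $j$ changes the conditional law of spin $i$ by at most $|J_{ij}|$ in total variation. By path coupling \cite{bd}, Glauber dynamics is within $\eta'$ of $P_\theta$ after $\lceil p\log(p/\eta')/(1-\beta)\rceil$ steps. So $\E_\theta t$ and $H(\theta)$ can be estimated to any inverse polynomial accuracy. Conditioning on all spins but one gives $H\ge\cosh^{-2}(2)$, while $H\le p^2$ and $|H'|\le2p^3$. It thus suffices to minimize the estimate of $|\E_\theta t-\bar t|$ over a grid of polynomial size.
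\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:sm}]
Use the real soft spins of Appx.~\ref{app:soft} in \eqref{eq:model}, with $z_1=M_0$ and $\theta=\vartheta$. Pad to dimension $p$ with independent standard Gaussian coordinates. Then $h$ has degree four and coefficients of size $O(p)$. Lems.~\ref{lem:cell} and \ref{lem:hub} and Prop.~\ref{prop:vt} use only the properties in Lem.~\ref{lem:soft}. The lower bound therefore follows as in the proof of Thm.~\ref{thm:main}.

By Lem.~\ref{lem:hub}(a), the map $\theta\mapsto\E_\theta z_1$ has slope between $c$ and $C$ within distance one of $\theta_\star$. Chebyshev's inequality gives the rate of the MLE. Integration by parts shows that $\hat\theta_{\rm SM}$ is unbiased and that
\[
n\Var(\hat\theta_{\rm SM})=-\E\,\partial_1^2h=m_0(12\,\E M_0^2-4)+\bar B\le9p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:full}]
Suppose that such a $\hat\zeta$ exists, and let $\Gamma:=p^{(1-\varepsilon)/2}$. Let $\phi(z)$ be the sufficient statistic of the full family. A field model is a known line $\zeta_0+\theta u$, with $t=u^\top\phi$. Let $\hat{\mathcal I}$ be the average of $\frac12(\phi(Z)-\phi(Z'))(\phi(Z)-\phi(Z'))^\top$ over $\lfloor n/2\rfloor$ disjoint pairs of observations. Define
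\[
\hat\theta:=\frac{u^\top\hat{\mathcal I}(\hat\zeta-\zeta_0)}{u^\top\hat{\mathcal I}u},\qquad\text{so that}\qquad
\hat\theta-\theta_\star=\frac{u^\top\hat{\mathcal I}(\hat\zeta-\zeta)}{u^\top\hat{\mathcal I}u}.
\]
Assume that $H_\star=u^\top\mathcal Iu\ge\rho p^2$ and that $P_{\theta_\star}$ has width at most $\beta$. As $|t|\le p$, the denominator is $(1+o_{\Prob}(1))H_\star$, and $\E\|\mathcal I^{-1/2}(\hat{\mathcal I}-\mathcal I)u\|^2\le Cp^2d/n$. The hypothesis gives
\[
\E[u^\top\mathcal I(\hat\zeta-\zeta)]^2\le\Gamma^2H_\star/n,\qquad\E\|\mathcal I^{1/2}(\hat\zeta-\zeta)\|^2\le\Gamma^2d/n .
\]
The numerator is therefore $O_{\Prob}(\Gamma\sqrt{H_\star/n}+\Gamma pd/n)$. Since $d\le\sqrt n$, we obtain $\sqrt{nH_\star}\,|\hat\theta-\theta_\star|=O_{\Prob}(\Gamma)$, uniformly over these models. This contradicts Thm.~\ref{thm:main} with $\varepsilon/4$ in place of $\varepsilon$.
\end{proof}

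\section{Technical tools}\label{app:tools}

\subsection{Soft spins and small tilts}\label{app:soft}

Fix a rational $\beta_0\in(1,\beta)$. Let $x_*$ be the positive root of $x=\tanh(\beta_0x)$, and let $\alpha$ be the multiple of $1/p$ nearest to $x_*$. For $m\le p$, we use two kinds of soft spin of stiffness $m$.
\begin{itemize}
\item An \emph{Ising soft spin} is a block $z\in\{\pm1\}^m$ with law $\nu_m\propto\exp(\beta_0m\bar z^2/2)$, where $\bar z$ is the average spin. Its value is $M:=\bar z/\alpha$. Its sign $\sigma$ is that of $\bar z$, with ties broken by $z_1$.
\item A \emph{real soft spin} is a variable $M$ with density $\nu_m\propto\exp\{-m(M^2-1)^2\}$, and $\sigma$ is its sign.
\end{itemize}

\begin{lemma}\label{lem:soft}
In both cases $(\sigma,M)$ has the law of $(-\sigma,-M)$, and $\E[e^{cm(M-\sigma)^2}\mid\sigma]\le2$. The soft spin can be sampled given its sign in polynomial time, with negligible error.
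\end{lemma}
\begin{proof}
Symmetry is clear. In the Ising case, let $F(x):=\beta_0x^2/2+\mathrm{Ent}((1+x)/2)$, where $\mathrm{Ent}$ is the binary entropy. On $[0,1]$ this function has a unique maximum at $x_*$, which is nondegenerate. So $F(x)\le F(x_*)-c(x-x_*)^2$ there. The total weight of $\{\bar z=x\}$ is at most $e^{mF(x)}$, and by Stirling's formula it is of order $m^{-1/2}e^{mF(x)}$ near $x_*$. Summing over $x$ bounds the exponential moment by a constant.

In the real case, the normalizing constant is of order $m^{-1/2}$, and $(x^2-1)^2\ge(x-1)^2$ for $x\ge0$. This gives the same bound. In both cases, decreasing $c$ brings the constant below $2$.

To sample, draw $M$ from its explicit one-dimensional law. In the Ising case, then draw a uniform block with that average.
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $R$ be small under $Q$, and let $P\propto e^RQ$. As $\kappa\to\infty$, we have $\E_Qe^R=1+o(1)$ and $\TV(P,Q)=o(1)$. Moreover, $\E_P|F|\le C(\E_QF^2)^{1/2}$ for every $F$, and $\E_Q[e^R\mathbf 1\{R>1\}]\le2e^{1-\sqrt\kappa}$. Consequently, a draw from $Q$ that is accepted with probability $\min(e^{R-1},1)$ has law $P$ up to a negligible error, and acceptance occurs with probability at least $c$.
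\end{lemma}
\begin{proof}
By convexity, $e^{|R|}-1\le2\kappa^{-1/2}e^{\sqrt\kappa|R|/2}$ for $\kappa\ge4$. Hence $\E_Q(e^R-1)^2\le8/\kappa$, and the first three claims follow from the Cauchy--Schwarz inequality. On $\{R>1\}$ we have $e^R\le e^{1-\sqrt\kappa}e^{\sqrt\kappa R}$, which gives the fourth. An accepted draw has law proportional to $\min(e^R,e)\,Q$.
\end{proof}

\subsection{Results from the literature}\label{app:cited}

\myparagraph{Hard-core predicates \cite{gl89}}
Under Asm.~\ref{asmp:owp}, for even $\kappa$ there are a permutation $\pi$ of $\{0,1\}^\kappa$ and a predicate $b:\{0,1\}^\kappa\to\{\pm1\}$, both with circuits of polynomial size, with the following property. For uniform $x$ and every polynomial size bound, the supremum of $|\E[b(x)F(\pi(x))]|$ over randomized circuits $F$ of that size with values in $[-1,1]$ is negligible.

\myparagraph{Unique satisfiability \cite{vv}}
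If a randomized polynomial-time algorithm finds, with probability at least $1/3$, the satisfying assignment of every formula that has exactly one, then $\mathrm{NP}=\mathrm{RP}$.

\myparagraph{Sensitivity of threshold functions \cite{drst}}
Let $f$ be a polynomial of degree at most two, let $x$ be uniform on $\{\pm1\}^m$, and let $x^{(i)}$ be $x$ with coordinate $i$ flipped. Then
\[
\sum_{i=1}^m\Prob\big(\mathbf 1\{f(x)\ge0\}\ne\mathbf 1\{f(x^{(i)})\ge0\}\big)\le Cm^{3/4}.
\]

\myparagraph{Bonami's inequality \cite[Ch.~9]{odonnell}}
A polynomial $f$ of degree at most $d_0$ in independent fair coins satisfies $\E f^4\le9^{d_0}(\E f^2)^2$.

\end{document}
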